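# Clustering in the two-dimensional zero-temperature stochastic Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that zero-temperature Glauber dynamics on $\mathbb Z^2$, started from independent spins of any density, reaches local consensus: two neighbouring spins disagree at time $t$ with probability at most $C(\log t)^{-c}$. For fair initial spins, the law of the process therefore converges to $\frac12\delta_++\frac12\delta_-$. This proves the clustering conjecture of Camia, De Santis and Newman. We also prove two one-sided forms of the predicted $t^{1/2}$ coarsening law. The main tool is an inequality that bounds the boundary length of small clusters by the production of entropy.

## 1. Introduction

For $\sigma\in\{-1,+1\}^{\mathbb Z^2}$, let $d_x(\sigma)$ be the number of neighbours of $x$ whose spin differs from $\sigma_x$. The site $x$ is *tied* on the event $\mathcal T_x=\{d_x=2\}$ and *unstable* on $\mathcal U_x=\{d_x\ge3\}$. In the zero-temperature stochastic Ising model $(\sigma(t))_{t\ge0}$, the spin at $x$ flips at rate
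$$c_x=\tfrac12\mathbf 1_{\mathcal T_x}+\mathbf 1_{\mathcal U_x}.$$
Let $\mu_t$ be the law of $\sigma(t)$, and let
$$\rho(t)=\mathbb P\big(\sigma_0(t)\ne\sigma_{e_1}(t)\big)$$
be the density of domain walls. The standard initial law is the product measure $\pi_p$, in which each spin is $+1$ with probability $p$.

A *cluster* is a nearest-neighbour connected component of equal spins. Distances and diameters are taken in the $\ell^\infty$ norm, and $Q_r=[-r,r]^2\cap\mathbb Z^2$.

### Previous results

For $p=\frac12$ this is the basic model of coarsening, and physicists predict $\rho(t)\asymp t^{-1/2}$ [3]. The rigorous results are much weaker.

- Nanda, Newman and Stein [16] proved that for $p=\frac12$ every spin flips infinitely often, although only finitely many of its flips lower the energy.
- Camia, De Santis and Newman [4] proved that for $p=\frac12$ every limit point of $\mu_t$ is carried by the absorbing states. These are the two constant configurations and the configurations made of straight stripes of width at least two. They showed that each constant configuration receives mass at least $\frac14$. They conjectured that stripes receive no mass, that is, $\rho(t)\to0$ [4, Remark 5.1].
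- Fontes, Schonmann and Sidoravicius [5] proved fixation at $+1$ for $p$ close to $1$. See [14] for high dimensions and [6] for positive temperature.
- Lacoin, Simenhaus and Toninelli [12] proved that a single large convex droplet shrinks by an anisotropic curve-shortening flow on the diffusive time scale.

To my knowledge, the description of the limit points in [4] has not been improved, and $\rho(t)\to0$ was known only for $p$ close to $0$ or $1$.

### New results

Call a law *symmetric* if it is invariant under the translations, rotations and reflections of $\mathbb Z^2$. Spin-flip symmetry is not required. Call it *associated* if increasing events are nonnegatively correlated. Call it *admissible* if it is symmetric, associated, ergodic under translations, and gives positive probability to every finite pattern. Examples are $\pi_p$ for $0<p<1$, and the plus Gibbs state of the Ising model at any positive temperature.

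**Theorem 1.** *If $\mu_0$ is admissible, then $\rho(t)\to0$. Moreover, there are absolute constants $c,C>0$ such that, if $\mu_0=\pi_p$ with $p\in[0,1]$, then*
$$\rho(t)\le C(\log t)^{-c}\qquad\text{for all }t\ge2 .$$

**Corollary 2.** *If $\mu_0=\pi_{1/2}$, then $\mu_t$ converges weakly to $\frac12\delta_++\frac12\delta_-$, where $\delta_\pm$ are the point masses on the constant configurations. If $\mu_0=\pi_p$ with $p\ge\frac12$, then every limit point of $\mu_t$ has the form $\theta\delta_++(1-\theta)\delta_-$ with $\theta\ge p$.*

In the terminology of [4], the two constant states are the only positive recurrent states, and the distance $R_*(t)$ from the origin to the boundary of its cluster tends to infinity in probability.

The method also detects the predicted exponent $\frac12$.

**Theorem 3.** *Let $\mu_0=\pi_{1/2}$.*

*(a) For every large $T$ there is $t\in[T,T^3]$ with $\rho(t)\ge c\,t^{-1/2}(\log t)^{-3/2}$.*

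*There is also a set $\mathcal G$ of times, of logarithmic density one, such that the following hold for all large $t\in\mathcal G$.*

*(b) Given $\sigma_0(t)\ne\sigma_{e_1}(t)$, the clusters of $0$ and $e_1$ both have diameter greater than $\sqrt t/(\log t)^2$ with probability at least $1-C/\log t$.*

*(c) With probability at least $c$, the configuration $\sigma(t)$ is constant on $Q_{t^{1/4}/\log t}$.*

The rate in Theorem 1 is far from the predicted one, and I do not obtain a power-law upper bound on $\rho$. Nor do I prove fixation for all $p>\frac12$.

### Outline

Stripes are absorbing, and a mixture of striped and constant states can be both symmetric and associated. So these properties of a limit point cannot exclude stripes. We work instead at finite times, on the spatial scale $\sqrt t$.

Suppose that $\rho$ is nearly constant over a long interval starting at time $s$.

1. At some much later time $t$, the rate $\delta(t)$ at which energy is dissipated and entropy is produced is much smaller than $1/t$ (Section 3).
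2. The boundaries of clusters of diameter at most $R$ have density at most about $R^2\delta(t)$ (Section 4). For $R$ of order $\sqrt t$ this is small.
3. With probability bounded below, a box of that size is surrounded by a circuit that confines the clusters of one sign (Section 2). Such a box contains few walls.
4. On the other hand, wall length does not travel farther than order $\sqrt t$ (Section 5). So the box has nearly the same wall density as it had at time $s$, which is close to $\rho(s)$ by ergodicity.

Steps 3 and 4 force $\rho(s)$ to be small.

The energy estimate is that of [16], and the use of entropy production follows [9, 7]. Step 2 is a lattice analogue of the bound $\text{length}\le\text{diameter}\cdot\int|\text{curvature}|$ for closed curves. Step 4 is modelled on the local area estimates for mean curvature flow [2]. Theorem 3(a) is in the spirit of Kohn and Otto [11].

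## 2. Preliminaries

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line. We write $\sigma^x$ for $\sigma$ with the spin at $x$ flipped, $f^x(\sigma)=f(\sigma^x)$, and $A^x=\{\sigma^x:\sigma\in A\}$. For any two sites, $\xi_{xy}=\mathbf 1\{\sigma_x\ne\sigma_y\}$. A function or event is *local* if it depends on finitely many spins.

We use three known facts.

**(F1) Preserved properties.** The dynamics is attractive, so by Harris's theorem [8], [13, Theorem II.2.14], $\mu_t$ is associated whenever $\mu_0$ is. Symmetry is clearly preserved. So is ergodicity, since $\sigma(t)$ is a translation-equivariant function of $\sigma(0)$ and an independent i.i.d. family of clocks and coins. Every finite pattern keeps positive probability, because with positive probability none of its clocks rings. Thus $\mu_t$ is admissible if $\mu_0$ is.

**(F2) Finite speed of propagation.** Let $\mu_0=\pi_p$. Suppose $f$ and $g$ are bounded by $1$, each depends on at most two spins, and their supports are at distance $L\ge C(1+t)$. Then
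$$|\operatorname{Cov}_{\mu_t}(f,g)|\le Ce^{-cL}.$$
Indeed, a spin at time $t$ is determined by the initial spins, clocks and coins within distance $m$, unless a chain of $m$ successive rings at neighbouring sites ends at it. Such a chain has probability at most $(5t)^m/m!$. Take $m=\lfloor L/3\rfloor$.

**(F3) The Russo–Seymour–Welsh theorem of Köhler-Schindler and Tassion** [10, Theorem 1]. For bond percolation on $\mathbb Z^2$, let $\mathcal C(m,n)$ be the event that $[-m,m]\times[-n,n]$ has an open left–right crossing. There is an increasing homeomorphism $\psi$ of $[0,1]$ such that, for every symmetric associated bond percolation and every $n\ge1$,
$$\mathbb P(\mathcal C(3n,n))\ge\psi\big(\mathbb P(\mathcal C(n,3n))\big).$$

No independence is assumed in (F3). This matters because we apply it at scale $\sqrt t$, far below the range in (F2).

**Lemma 4.** *Let $G_n$ be the event that every edge in $Q_{n-1}$ with disagreeing endpoints has an endpoint in a cluster of diameter at most $6n$. There is an absolute constant $c_0>0$ such that $\mu(G_n)\ge c_0$ for every symmetric associated $\mu$ and every $n\ge1$.*

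*Proof.* Declare an edge open if both its endpoints are plus. This bond percolation is symmetric and associated.

Suppose that $\mathcal C(n,3n)$ has probability at least $\frac12$. By (F3) and association, with probability at least $\psi(\frac12)^4$, the rectangle $[-3n,3n]\times[n,3n]$ and its three rotations about the origin are all crossed in the long direction. The crossings contain a circuit of plus sites in $Q_{3n}$ surrounding $Q_{n-1}$. Every minus cluster meeting $Q_{n-1}$ then lies in $Q_{3n}$.

Otherwise, by planar duality, with probability at least $\frac12$ the dual rectangle $[-n+\frac12,n-\frac12]\times[-3n-\frac12,3n+\frac12]$ has a top–bottom dual path that crosses only closed edges. Translate this decreasing event by $2ne_1$ and take its four rotations. With probability at least $2^{-4}$ they all occur, and they produce a dual circuit around $Q_n$ inside $[-3n,3n]^2$. Every plus cluster meeting $Q_{n-1}$ then lies in $Q_{3n}$.

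In both cases $G_n$ occurs, because a disagreeing edge has one endpoint of each sign. ∎

## 3. Dissipation

Let $\mu$ be symmetric, and write $\mu_\Lambda$ for its marginal on a finite set $\Lambda$. The event $\mathcal T_x$ is invariant under flipping $x$. For $\Lambda\supseteq x+Q_1$, set
$$D_{x,\Lambda}=\sum_{\eta\in\{\pm1\}^\Lambda}\mathbf 1_{\mathcal T_x}(\eta)\Big(\sqrt{\mu_\Lambda(\eta)}-\sqrt{\mu_\Lambda(\eta^x)}\Big)^2 .$$
By the triangle inequality in $\ell^2$, this is nondecreasing in $\Lambda$. Define
$$D=\sup_\Lambda D_{0,\Lambda},\qquad u=\mu(\mathcal U_0),\qquad \delta=D+u .$$
We call $\delta$ the *dissipation* of $\mu$. For $\mu=\mu_t$ we write $D(t)$, $u(t)$ and $\delta(t)$.

Let $f\ge0$ be a local function that vanishes off $\mathcal T_x$. For large $\Lambda$ we have $\mu(f^x)=\sum_\eta f(\eta)\mu_\Lambda(\eta^x)$. The triangle inequality in $\ell^2$ with weights $f(\eta)$ gives
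$$\Big|\sqrt{\mu(f)}-\sqrt{\mu(f^x)}\Big|\le\sqrt{\|f\|_\infty\,\delta}.\tag{1}$$

Let $h(r)=-r\log r-(1-r)\log(1-r)$.

**Lemma 5.** *Let $\mu_0$ be admissible, $0\le s\le t$ and $M\ge3$. Then*
$$\int_s^t u(\tau)\,d\tau\le\rho(s)-\rho(t),\tag{2}$$
$$\int_s^t\delta(\tau)\,d\tau\le h(\rho(t))+2\big(\rho(s)-\rho(t)\big)\log M+\frac tM .\tag{3}$$
*In particular, $\rho$ is nonincreasing.*

*Proof.* By symmetry,
$$\rho'(t)=2\,\mu_t\big(c_x(1-d_x/2)\big)=-\mu_t\big((d_x-2)\mathbf 1_{\mathcal U_x}\big)\le-u(t).$$
This gives (2).

For (3), let $\nu$ be the marginal of $\mu_\tau$ on $Q_N$. It is strictly positive and continuously differentiable in $\tau$. Let $H(\tau)=-\sum_\eta\nu(\eta)\log\nu(\eta)$, and put
$$q_x(\eta)=\mu_\tau\big(c_x\mathbf 1\{\sigma|_{Q_N}=\eta\}\big)\le\nu(\eta).$$
Since $\nu'(\eta)=\sum_{x\in Q_N}(q_x(\eta^x)-q_x(\eta))$, we have
$$H'(\tau)=\sum_{x\in Q_N}\sum_\eta q_x(\eta)\log\frac{\nu(\eta)}{\nu(\eta^x)} .$$

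Each summand is at least $-q_x(\eta)\nu(\eta^x)/\nu(\eta)\ge-\nu(\eta^x)$. So each boundary site $x\in Q_N\setminus Q_{N-1}$ contributes at least $-1$.

For $x\in Q_{N-1}$ we have $q_x=c_x\nu$. Using $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$, the configurations in $\mathcal T_x$ contribute
$$\frac14\sum_{\eta\in\mathcal T_x}\big(\nu(\eta)-\nu(\eta^x)\big)\log\frac{\nu(\eta)}{\nu(\eta^x)}\ \ge\ D_{x,Q_N}(\tau).$$
Using $a\log(a/b)\ge-a\log M-b/M$, the configurations in $\mathcal U_x$ contribute at least $-u(\tau)\log M-1/M$. Hence, for $1\le k\le N$,
$$H'(\tau)\ge|Q_{N-k}|\,D_{0,Q_k}(\tau)-|Q_N|\big(u(\tau)\log M+1/M\big)-8N .$$

A configuration on $Q_N$ is determined by its left column and by the variables $\xi$ on horizontal edges. Subadditivity of entropy therefore gives
$$H(t)\le(2N+1)\log2+|Q_N|\,h(\rho(t)).$$
Also $H(s)\ge0$. Integrate the bound on $H'$, divide by $|Q_N|$, and let first $N\to\infty$ and then $k\to\infty$. This yields
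$$\int_s^tD\le h(\rho(t))+\log M\int_s^tu+\frac tM .$$
Adding $\int_s^t u$ and using (2) proves (3). ∎

## 4. Small clusters force dissipation

This section concerns a fixed symmetric law $\mu$ with dissipation $\delta$. Let $\rho_R$ be the probability that the endpoints of a given edge disagree and at least one of them lies in a cluster of diameter at most $R$.

**Proposition 6.** *For every $R\ge1$,*
$$\rho_R\le C\big(R^2\delta+R^{-10}\big).$$

A *plaquette* is a $2\times2$ block of sites. It is a *cross* if its spins form a checkerboard. It is *flat* if it consists of two adjacent plus sites and two adjacent minus sites, or equivalently if both of its diagonal pairs disagree. We first show that crosses are rare.

**Lemma 7.** *For every integer $k\ge1$, a given plaquette is a cross with probability at most $C(k^4\delta+2^{-k})$.*

*Proof.* We begin with a consequence of (1). Let $A$ be a local event and let $x_1,\dots,x_m$ be fixed sites. Starting from $\sigma\in A$, flip these sites in order, but abort as soon as the site about to be flipped is unstable. Suppose that, for every $\sigma\in A$, each site reached is tied or unstable when its turn comes. Let $A'$ be the set of final configurations of the runs that do not abort. Then
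$$\mu(A)\le2\mu(A')+8m^2\delta.\tag{4}$$
To see this, put $A_0=A$ and $A_i=(A_{i-1}\cap\mathcal T_{x_i})^{x_i}$, so that $A_m=A'$. Since $A_{i-1}\subseteq\mathcal T_{x_i}\cup\mathcal U_{x_i}$, inequality (1) gives
$$\sqrt{\mu(A_{i-1})}\le\sqrt{\mu(A_{i-1}\cap\mathcal T_{x_i})}+\sqrt u\le\sqrt{\mu(A_i)}+2\sqrt\delta .$$
Summing over $i$ and squaring proves (4).

Now consider the cross with $\sigma_{(0,0)}=\sigma_{(1,1)}=-1$ and $\sigma_{(1,0)}=\sigma_{(0,1)}=+1$. The other cross is treated by exchanging signs. Let $a\in\{1,2,\dots,\infty\}$ be the length of its east arm, that is, the largest value such that
$$\sigma_{(i,0)}=+1\quad\text{and}\quad\sigma_{(i,1)}=-1\qquad\text{for all }1\le i\le a.$$
Define the length $b$ of the north arm by exchanging the coordinates.

*A short arm.* Fix a value $a<k$. By maximality, $\sigma_{(a+1,1)}=+1$ or $\sigma_{(a+1,0)}=-1$.

- In the first case, flip $(1,1),\dots,(a,1)$. At its turn, each site disagrees with its west and south neighbours. The last one also disagrees with its east neighbour.
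- In the second case, flip $(1,0),\dots,(a,0)$. At its turn, each site disagrees with its west and north neighbours. The last one also disagrees with its east neighbour.

In both cases (4) applies with $A'=\emptyset$. Sum over $a$, and argue in the same way for $b$. Crosses with $\min(a,b)<k$ thus have probability at most $Ck^3\delta$.

*Two long arms.* Suppose $a,b\ge k$, and let $S=\{1,\dots,k\}^2$. The sites immediately below $S$ and immediately to its left are plus, and the first column of $S$ is minus. Order $S$ row by row from the bottom, and from left to right within each row.

Consider first the event that $S$ contains a plus site, and flip the sites of $S$ in this order. Let $z$ be the first site of $S$ that was plus initially. Each site before $z$ has plus neighbours to its west and south at its turn. The site $z-e_1$ lies in $S$ and has a third plus neighbour, namely $z$. So the run aborts before reaching $z$, and (4) bounds the probability of this event by $8k^4\delta$.

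There remains the event $A$ on which $S$ is entirely minus. Let $\lambda\subseteq S$ be a Young diagram, that is, a subset closed under moving down or left within $S$. Flipping the sites of $\lambda$ in our order satisfies the hypothesis of (4). Call the resulting event $A'_\lambda$. On $A'_\lambda$ the set of plus sites in $S$ is exactly $\lambda$, so these events are disjoint. There are $\binom{2k}{k}\ge2^k$ diagrams, so some $\lambda$ has $\mu(A'_\lambda)\le2^{-k}$. Then (4) gives $\mu(A)\le2^{1-k}+8k^4\delta$. ∎

*Proof of Proposition 6.* Call a cluster *small* if its diameter is at most $R$. A global spin flip does not change $\delta$, so it suffices to bound the density of boundary edges of small minus clusters.

**Step 1: regular and irregular corners.** A site is a *corner* if it disagrees with at least one horizontal neighbour and at least one vertical neighbour. Call $x$ *regular* if there are $a,b\in\{\pm1\}$ such that
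$$\begin{aligned}\sigma_{x+ae_1}=\sigma_{x+be_2}=\sigma_{x+ae_1+be_2}&=-1,\\ \sigma_{x-ae_1}=\sigma_{x-be_2}=\sigma_{x-ae_1-be_2}&=+1 .\end{aligned}\tag{5}$$
This condition does not involve $\sigma_x$. A regular site is a tied corner and belongs to no cross.

Let $\iota$ be the probability that $0$ is a corner but is not regular. Such a corner $x$ is unstable or tied. If it is tied, it disagrees with exactly two neighbours $x+ae_1$ and $x+be_2$. Since it is not regular, either $\sigma_{x+ae_1+be_2}=\sigma_x$ or $\sigma_{x-ae_1-be_2}=-\sigma_x$. So $x$ belongs to a cross in $\sigma$ or in $\sigma^x$. By (1) and Lemma 7, $\iota\le C(k^4\delta+2^{-k})$. Taking $k=\lceil R^{1/4}\rceil$ gives
$$R\,\iota\le C\big(R^2\delta+R^{-10}\big).\tag{6}$$

For regular $x$, let $K_x$ be the cluster containing the three minus sites in (5). The two minus neighbours of $x$ are connected through $x+ae_1+be_2$. Flipping $x$ therefore changes $K_x$ only by adding or deleting $x$. One of these neighbours lies in the row of $x$ and the other in its column. Hence **flipping $x$ does not change the bounding rectangle of $K_x$**.

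For regular $x$, put $j_x=+1$ if $x$ disagrees with its east neighbour, and $j_x=-1$ if it disagrees with its west neighbour. Flipping $x$ reverses the sign of $j_x$.

**Step 2: a counting inequality.** A *facet* is a maximal sequence of vertical edges $\{(i,y),(i,y+1)\}$, $l\le i\le r$, whose lower endpoints all have one sign and whose upper endpoints all have the other sign. Its minus endpoints lie in a single cluster, to which we assign the facet.

A finite facet has $r-l+1$ edges and spans $r-l$ flat plaquettes with constant rows. Call such plaquettes *horizontal*. Each horizontal plaquette is spanned by exactly one facet.

By maximality, at least one of the sites $(r,y)$ and $(r,y+1)$ disagrees with its east neighbour, and is thus a corner. Call it the *right end* of the facet. If both sites do, they lie in a cross, neither is regular, and we choose the lower one. Define the *left end* in the same way.

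Any site lies on at most two facets. A regular site $x$ lies on exactly one facet, and that facet is assigned to $K_x$. If $j_x=1$, then $x$ is its right end and not its left end. If $j_x=-1$, the reverse holds.

Let $K$ be a small minus cluster, and let $\ell(K)$ be the least first coordinate of its sites. For each facet of $K$, write
$$r-l=(r-\ell(K))-(l-\ell(K)).$$
Both brackets lie in $[0,R]$. Sum over the facets of $K$, and discard the nonpositive terms that come from irregular left ends. This gives
$$\#\{\text{horizontal plaquettes of }K\}\le\sum_{\substack{x\text{ regular}\\ K_x=K}}j_x\,(x_1-\ell(K))+R\,I(K),\tag{7}$$
where $I(K)$ is the number of facets of $K$ with an irregular right end.

Let $F$ be the probability that a given plaquette is horizontal and its minus sites lie in a small cluster. Let $B$ be the local event that $0$ is regular and $K_0$ is small. Define the local function $g$ to be $-\ell(K_0)$ on $B$ and $0$ elsewhere. Then $0\le g\le R$. By Step 1, both $B$ and $g$ are invariant under flipping $0$.

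Sum (7) over the small minus clusters meeting $Q_N$, take expectations, divide by $|Q_N|$, and let $N\to\infty$. For fixed $R$ the boundary errors are $O(N)$, so translation invariance gives
$$F\le\mu(j_0g)+2R\,\iota.$$

Now take $f=g\,\mathbf 1\{j_0=1\}$. Then $j_0g=f-f^0$, and both $\mu(f)$ and $\mu(f^0)$ are at most $R\mu(B)$. By (1),
$$\mu(j_0g)\le\sqrt{R\delta}\,\Big(\sqrt{\mu(f)}+\sqrt{\mu(f^0)}\Big)\le2R\sqrt{\delta\,\mu(B)}.$$
Therefore
$$F\le2R\sqrt{\delta\,\mu(B)}+2R\,\iota.\tag{8}$$

**Step 3: bounding $\mu(B)$ in terms of $F$.** On $B$, with $a,b$ as in (5), consider the plaquette $\{0,\ ae_1,\ -be_2,\ ae_1-be_2\}$. Its diagonal pair $ae_1,-be_2$ disagrees. So it is flat for exactly one of the two values of $\sigma_0$, and in that case its minus sites lie in $K_0$.

Let $B_*\subseteq B$ be the event that this plaquette is flat. Then $B$ is the disjoint union of $B_*$ and $(B_*)^0$. There are four plaquettes at $0$ and two orientations, so $\mu(B_*)\le8F$ by symmetry. By (1),
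$$\mu(B)\le3\mu(B_*)+2\delta\le24F+2\delta.\tag{9}$$
Insert (9) into (8) and use the arithmetic–geometric mean inequality. We obtain $F\le\frac12F+CR^2\delta+2R\,\iota$, and so
$$F\le CR^2\delta+4R\,\iota.\tag{10}$$

**Step 4: conclusion.** A finite facet has one more edge than it has plaquettes, and it has exactly one right end. The density of vertical boundary edges of small minus clusters is therefore at most $F+\mu(B)+2\iota$. The proposition follows from (6), (9), (10) and symmetry. ∎

## 5. Wall length spreads at most diffusively

Fix a $C^2$ function $\phi$ on $\mathbb R^2$ that is positive on $(-\frac12,\frac12)^2$ and zero elsewhere. Identify each edge with its midpoint. For $n\ge4$, put
$$w(z)=\frac{\phi(z/n)}{\sum_e\phi(e/n)},\qquad V_n(\sigma)=\sum_ew(e)\,\xi_e .$$
Thus $V_n$ is a weighted average of the variables $\xi_e$ over edges in $Q_{n-1}$. The derivatives of $w$ of order $k\le2$ are $O(n^{-2-k})$.

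**Lemma 8.** *If $\mu_0$ is admissible and $0\le s\le t\le n^2$, then*
$$\mathbb E\big|V_n(\sigma(t))-V_n(\sigma(s))\big|\le C\Big(\rho(s)-\rho(t)+\frac{t}{n^2}\,\rho(s)+\frac1n\Big).$$

*Proof.* Only flips in $Q_n$ affect $V_n$. By Taylor's formula,
$$\begin{aligned}V_n^x-V_n&=\sum_{v=\pm e_1,\pm e_2}w(x+\tfrac v2)\,(1-2\xi_{x,x+v})\\&=(4-2d_x)\,w(x)-\sum_{i=1}^2\partial_iw(x)\big(\xi_{x,x+e_i}-\xi_{x,x-e_i}\big)+O(n^{-4}).\end{aligned}\tag{11}$$
We estimate the drift $\mathcal LV_n=\sum_xc_x(V_n^x-V_n)$ in $L^1(\mu_\tau)$.

The first term of (11) vanishes at tied sites, so it contributes at most $Cu(\tau)$. Since $\mu_\tau(c_x)\le\mu_\tau(d_x)=4\rho(\tau)$, the error term contributes at most $C\rho(\tau)/n^2$.

For the middle term, let $E,W,N,S$ denote the four neighbours of $x$. If exactly one of $E$ and $W$ disagrees with $x$, then $c_x=\frac12(\xi_{xN}+\xi_{xS})$. Using $\xi_{yz}=\xi_{xy}+\xi_{xz}-2\xi_{xy}\xi_{xz}$, we get the exact identity
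$$\begin{aligned}c_x(\xi_{xE}-\xi_{xW})&=\tfrac12(\xi_{xE}-\xi_{xW})(\xi_{xN}+\xi_{xS})\\&=\tfrac12(\xi_{xE}-\xi_{Wx})-\tfrac14(\xi_{NE}-\xi_{WS})-\tfrac14(\xi_{SE}-\xi_{WN}).\end{aligned}$$
In each bracket of the last line, the first pair of sites is a translate of the second. The translations are $(1,0)$, $(1,1)$ and $(1,-1)$ respectively.

Summation by parts therefore turns $\sum_x\partial_1w(x)\,c_x(\xi_{xE}-\xi_{xW})$ into a sum of $O(n^2)$ variables $\xi_{yz}$ with coefficients $O(n^{-4})$. Each of these variables has mean at most $2\rho(\tau)$. The term $i=2$ is treated in the same way. Hence
$$\mu_\tau\big(|\mathcal LV_n|\big)\le C\big(u(\tau)+\rho(\tau)/n^2\big).$$
By (2), the integral of this over $[s,t]$ is at most $C(\rho(s)-\rho(t)+t\rho(s)/n^2)$.

It remains to bound the martingale increment
$$V_n(\sigma(t))-V_n(\sigma(s))-\int_s^t\mathcal LV_n(\sigma(\tau))\,d\tau.$$
By (11), a flip changes $V_n$ by $O(n^{-2})$ at an unstable site and by $O(n^{-3})$ at a tied site. The second moment of the increment is therefore
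$$\int_s^t\sum_x\mu_\tau\big(c_x(V_n^x-V_n)^2\big)\,d\tau\le Cn^2\int_s^t\big(n^{-4}u(\tau)+n^{-6}\big)\,d\tau\le\frac C{n^2},$$
where we used (2) and $t\le n^2$. ∎

## 6. Proof of Theorem 1 and Corollary 2

*Proof of Theorem 1.* The cases $p=0$ and $p=1$ are trivial, so let $\mu_0$ be admissible. Fix $T\ge3$ and $s\in[0,T]$, and put
$$\Delta=\rho(s)-\rho(T^2),\qquad \varepsilon(s,T)=\sup_{n\ge4\sqrt T}\mathbb E\big|V_n(\sigma(s))-\rho(s)\big| .$$

Apply (3) on $[T,T^2]$ with $M=T^2$. This gives $\int_T^{T^2}\delta\le2+4\Delta\log T$. Since $\int_T^{T^2}dt/t=\log T$, there is a deterministic time $t\in[T,T^2]$ with
$$t\,\delta(t)\le4\Delta+\frac2{\log T}.$$

Let $n=\lceil A\sqrt t\,\rceil$, where $A\ge4$ will be an absolute constant. On the event $G_n$ of Lemma 4, every edge that contributes to $V_n$ borders a cluster of diameter at most $6n$. Proposition 6, applied to $\mu_t$ with $R=6n$, gives
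$$\mu_t(V_n\mathbf 1_{G_n})\le C\big(n^2\delta(t)+n^{-10}\big)\le CA^2\Big(\Delta+\frac1{\log T}\Big).$$

By Lemma 4, $\mu_t(G_n)\ge c_0$. The triangle inequality and Lemma 8 now give
$$\begin{aligned}c_0\,\rho(s)&\le\mu_t(V_n\mathbf 1_{G_n})+\mathbb E\big|V_n(\sigma(t))-V_n(\sigma(s))\big|+\mathbb E\big|V_n(\sigma(s))-\rho(s)\big|\\&\le CA^2\Big(\Delta+\frac1{\log T}\Big)+\frac{C}{A^2}\,\rho(s)+\varepsilon(s,T),\end{aligned}$$
with $C$ independent of $A$. Choose $A$ so that $C/A^2\le c_0/2$. We obtain an absolute constant $C_*\ge2$ such that
$$\rho(s)\le C_*\Big(\rho(s)-\rho(T^2)+\frac1{\log T}+\varepsilon(s,T)\Big).\tag{12}$$

*Admissible initial laws.* The law $\mu_s$ is ergodic, and each $\xi_e$ has mean $\rho(s)$ under it. The weights $w$ differ from their unit translates by $O(1/n)$ in $\ell^1$. The mean ergodic theorem therefore gives $\varepsilon(s,T)\to0$ as $T\to\infty$, for each fixed $s$.

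Write $\rho(\infty)$ for the limit of the monotone function $\rho$. Letting $T\to\infty$ in (12) gives $\rho(s)\le C_*(\rho(s)-\rho(\infty))$. Letting $s\to\infty$ then gives $\rho(\infty)=0$.

*Product initial laws.* By (F2),
$$\operatorname{Var}V_n(\sigma(s))\le\|w\|_\infty\,\sup_e\sum_{e'}\big|\operatorname{Cov}_{\mu_s}(\xi_e,\xi_{e'})\big|\le\frac{C(1+s)^2}{n^2}.$$
For $s\ge2$ take $T=s^4$, so that $\varepsilon(s,T)\le C/s$. With $\kappa=1-1/C_*\in[\frac12,1)$, inequality (12) becomes
$$\rho(s^8)\le\kappa\,\rho(s)+\frac C{\log s}.$$
Along $s_k=2^{8^k}$ this reads $\rho(s_{k+1})\le\kappa\rho(s_k)+C8^{-k}$, so $\rho(s_k)\le C\kappa^k$. By monotonicity, $\rho(t)\le C(\log t)^{-c}$ for all $t\ge2$, with $c=\log_8(1/\kappa)$. ∎

*Proof of Corollary 2.* By Theorem 1, every limit point has the form $\theta\delta_++(1-\theta)\delta_-$. For $p=\frac12$, spin-flip symmetry gives $\theta=\frac12$.

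For $p>\frac12$, construct the dynamics as follows. At rate one, each site discards one of its four neighbours uniformly at random and adopts the majority spin of the other three. This follows any strict majority and breaks ties fairly, so it has the correct rates.

Given the clocks and the discarded neighbours, $\sigma_0(t)$ is an increasing odd function $f$ of finitely many initial spins. In particular, $\pi_{1/2}(f=1)=\frac12$. Every increasing $\pm1$-valued function with this last property satisfies $\pi_p(f=1)\ge p$ for $p\ge\frac12$. This is [15, Lemma 5.1], which is applied in the same way to deterministic tie-breaking in [1]. Hence $\mathbb P(\sigma_0(t)=1)\ge p$ for all $t$, and $\theta\ge p$. ∎

## 7. Proof of Theorem 3

Let $\mu_0=\pi_{1/2}$. By (F2), for each $T\ge1$ there is an integer $L\le CT$ such that
$$\mathbb P\big(\sigma_0(T)\ne\sigma_{Le_1}(T)\big)\ge\tfrac14.\tag{13}$$
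A union bound along the segment from $0$ to $Le_1$ gives $\rho(T)\ge c/T$.

For $S\ge2$, apply (3) on $[S,2S]$ with $M=S^3$. Use the elementary bound $h(r)\le r\log M+1/M$, together with $\rho(S)\ge c/S$. The result is
$$\int_S^{2S}\delta(t)\,dt\le C\rho(S)\log S.\tag{14}$$

**Part (a).** Take $L$ as in (13). Let $z=Le_1$ and $\Gamma(t)=\mu_t(\xi_{0z})$. Then
$$\Gamma'(t)=\sum_{x\in\{0,z\}}\mu_t\big(c_x(1-2\xi_{0z})\big).$$
The tied configurations contribute $\frac12(\mu_t(A)-\mu_t(A^x))$ to the term at $x$, where $A=\mathcal T_x\cap\{\sigma_0=\sigma_z\}$. The unstable configurations contribute at most $u$ in absolute value. We have $\mu_t(\mathcal T_x)\le2\rho$ and $u\le\min(2\rho,\delta)$. So (1) gives $|\Gamma'|\le C\sqrt{\rho\,\delta}$. By Cauchy–Schwarz and (14),
$$\int_S^{2S}|\Gamma'(t)|\,dt\le C\rho(S)\sqrt{S\log S}.$$

Suppose that $\rho(t)\le\epsilon\,t^{-1/2}(\log t)^{-3/2}$ throughout $[T,T^3]$, where $\epsilon\le1$. Cover this interval by $O(\log T)$ intervals $[S,2S]$ with $S\in[T,T^3]$. Each contributes at most $C\epsilon/\log T$ to the variation of $\Gamma$. Therefore
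$$\tfrac14\le\Gamma(T)\le\Gamma(T^3)+C\epsilon\le L\rho(T^3)+C\epsilon\le CT^{-1/2}+C\epsilon .$$
This is impossible when $\epsilon$ is a small absolute constant and $T$ is large.

**The set $\mathcal G$.** Define
$$\mathcal G=\{t\ge2:\ t\,\delta(t)\le\rho(t)(\log t)^3\}.$$
The numbers $\log\big(\rho(2^k)/\rho(2^{k+1})\big)$ are nonnegative. Their sum over $k\le K$ is $O(K)$, because $\rho(t)\ge c/t$. So $\rho(2^k)\le k\rho(2^{k+1})$ for all $k$ outside a set of density zero.

For these $k$, inequality (14) gives
$$\int_{2^k}^{2^{k+1}}\frac{t\,\delta(t)}{\rho(t)}\,\frac{dt}t\le Ck^2.$$
By Markov's inequality, $[2^k,2^{k+1}]\setminus\mathcal G$ has $dt/t$-measure at most $C/k$. Hence
$$\frac1{\log T}\int_{\mathcal G\cap[2,T]}\frac{dt}t\longrightarrow1,$$
which says that $\mathcal G$ has logarithmic density one.

Write $\rho_R(t)$ for the quantity $\rho_R$ under $\mu_t$. For $t\in\mathcal G$, Proposition 6 gives
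$$\rho_R(t)\le C\Big(\frac{R^2(\log t)^3}{t}\,\rho(t)+R^{-10}\Big).\tag{15}$$

**Part (b).** Take $R=\sqrt t/(\log t)^2$ in (15). Since $\rho(t)\ge c/t$, we get $\rho_R(t)/\rho(t)\le C/\log t$, which is the claim.

**Part (c).** Take $n=\lfloor t^{1/4}/\log t\rfloor+1$. If $G_n$ occurs and $\sigma(t)$ is not constant on $Q_{n-1}$, then some disagreeing edge of $Q_{n-1}$ borders a cluster of diameter at most $6n$. By (15), this has probability at most $Cn^2\rho_{6n}(t)\le C/\log t$. Lemma 4 now shows that $\sigma(t)$ is constant on $Q_{n-1}$ with probability at least $c_0-C/\log t$. ∎
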